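# Reset words of length n³/10 + o(n³)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every synchronizing automaton with $n$ states has a reset word of length at most $n^3/10+o(n^3)$. The best previous leading coefficient was about $0.1654$. We also prove the first subquadratic bounds for the triple rendezvous time and the compress-with-another threshold. The proof uses uncrossing arguments akin to the one that Ferens and Szykuła used for completely reachable automata.

## 1. Introduction

An automaton has a set $Q$ of $n$ states and a finite alphabet, whose letters act as maps $Q\to Q$. We write $qw$ and $Sw$ for images under a word $w$. The word *compresses* $S$ if $|Sw|<|S|$, and is a *reset word* if $|Qw|=1$. An automaton with a reset word is *synchronizing*. Černý's conjecture asserts that it then has one of length at most $(n-1)^2$.

### Previous results

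Pin and Frankl [P, F] proved that any $k\ge2$ states of a synchronizing automaton can be compressed in $\binom{n-k+2}{2}$ letters. This gives reset words of length at most $(n^3-n)/6$. Szykuła [S1] lowered the leading coefficient to about $0.1664$, and Shitov [Sh] to about $0.1654$. The latter is still the record [S2, RV].

Reaching the coefficient $7/48\approx0.1458$ has been an open problem since Trahtman's attempt [T], which rested on a false lemma [GJT]. That coefficient would follow from the conjectured linear bound on avoiding words [S2, §2.2].

Two related quantities are conjectured to be linear [BJ, S2].

- The *triple rendezvous time* is the least length of a word merging some three states. The best upper bound is about $0.1545n^2+O(n)$, due to Gonze and Jungers [GJ]. The value can be $\lfloor4n/3\rfloor$ [Z].
- The *compress-with-another threshold* of a state is the least length of a word merging it with some other state. Szykuła [S1, Open Problem 4] asked for a good bound in strongly connected synchronizing automata. To our knowledge, only quadratic bounds were known.

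### New results

All error terms depend only on $n$, and not on the automaton or its alphabet.

**Theorem A.** Every synchronizing automaton with $n$ states has a reset word of length at most $n^3/10+o(n^3)$.

**Theorem B.** In a strongly connected synchronizing automaton, every set of $k\ge2$ states is compressed by a word of length at most
$$n\cdot\max\{n/2-k,\,0\}+o(n^2).$$

**Theorem C.** In strongly connected synchronizing automata, every state has compress-with-another threshold $o(n^2)$. In all synchronizing automata, the triple rendezvous time is $o(n^2)$.

Theorem A settles the $7/48$ problem unconditionally and goes beyond it. Theorem B improves the Pin–Frankl bound whenever $k/n$ is bounded away from $0$ and $1$. We do not prove Černý's conjecture, a subcubic reset bound, or the two linear conjectures. We give no explicit rates for the error terms.

### Method

Ferens and Szykuła [FS] observed that a word properly extending a union of two sets properly extends one of them. Crossing sets can therefore be replaced by a better set, until the remaining family has no crossings.

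We apply uncrossing arguments in a similar spirit to sets that are *hard to compress*, using the graph of pairs that can be merged within a given time. Sections 4 and 5 uncross extremal sets when this graph is dense on the image of a suitable short word. Section 6 uncrosses weighted sets when it is sparse. We also use Hamidoune's method of atoms [Hm], Hajnal's argument on intersections of maximum cliques [Hj], and the Ruzsa–Szemerédi removal argument [RS].

## 2. Preliminaries

Until the final reductions, all automata are strongly connected and synchronizing.

Let $D(p,q)$ be the least length of a word merging $p$ and $q$. Then
$$D(pu,qu)\ge D(p,q)-|u|. \tag{1}$$
Let $G_t$ be the graph on $Q$ joining distinct states with $D\le t$. Call its independent sets *$t$-separated*, and let $\alpha(t)$ be their maximum size. A word $u$ with $|u|\le t$ maps a $t$-separated set injectively onto a $(t-|u|)$-separated set.

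Along a shortest merging word, $D$ decreases by one at each step. Hence
$$\alpha(t)\ge2\quad\Longrightarrow\quad G_t\text{ has at least }\lfloor t\rfloor\text{ edges}. \tag{2}$$
In particular, $\alpha(t)=1$ for $t\ge\binom n2$.

A set of size $k>\alpha(t)$ can be compressed in $t$ letters. Repeatedly applying a shortest compressing word thus gives a reset word of length at most
$$\sum_{k=2}^n\min\{t:\alpha(t)<k\}=\sum_{t=0}^{\infty}(\alpha(t)-1). \tag{3}$$

The first lemma is the standard ascending-chain argument; compare [S1, Lemma 1] and [BS].

**Lemma 1.** If $S,X\subseteq Q$ and $|S|\ge2$, then some word $u$ with $|u|<n$ satisfies $|\{s\in S:su\in X\}|\ne1$.

*Proof.* Let $V_j\subseteq\mathbb R^Q$ be spanned by the vectors $\sum_{s\in S}e_{su}$ with $|u|\le j$. Once two consecutive spaces agree, the chain is constant. So $V_{n-1}$ contains these vectors for all words $u$. A reset word shows that it contains some $e_q$.

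If the lemma failed, the functional $x\mapsto |S|\sum_{p\in X}x_p-\sum_{p\in Q}x_p$ would vanish on $V_{n-1}$. But its value at $e_q$ is $|S|-1$ or $-1$. ∎

**Lemma 2.** For every $\eta\in(0,1)$ there is $\theta>0$ such that every graph on sufficiently many vertices $n$ has a set $E_0$ of at most $\eta n^2$ edges with the following property. If a vertex set $X$ spans at most $\theta n^2$ edges, then some set of at most $\eta n$ vertices meets every edge inside $X$ that is not in $E_0$.

*Proof.* Put $\xi=\eta/10$. Szemerédi's regularity lemma [Sz] gives an equitable partition into parts $V_1,\dots,V_m$, with $1/\xi\le m\le m_0(\xi)$, in which all but $\xi m^2$ pairs are $\xi$-regular. Let $E_0$ consist of the edges inside parts, in irregular pairs, or in pairs of density below $2\xi$. Then $|E_0|\le6\xi n^2$.

Let $Z$ be the union of those sets $X\cap V_i$ that have size below $\xi|V_i|$. Then $|Z|\le\xi n$. Suppose an edge inside $X\setminus Z$ is not in $E_0$. Regularity of its pair gives at least $\xi^3(n/2m_0)^2$ edges inside $X$. So $\theta=\xi^3/(5m_0^2)$ works. ∎

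### Passing to a limit

If one of our asymptotic bounds failed, a sequence of automata with $n\to\infty$ would violate it by a fixed normalized margin. We therefore fix an arbitrary sequence with $n\to\infty$ and take its ultraproduct along a nonprincipal ultrafilter.

From now on, states, words and lengths are sequences of such objects modulo the ultrafilter. The symbols $\lim$, $o$ and $O$ refer to the ultrafilter. Parameters such as $\tau,\varepsilon,\gamma,\eta$ are ordinary real constants. A set is *internal* if it is given by a sequence of sets. The finite statements above apply coordinatewise to internal objects.

We use these standard facts; see [L, ES] for the measure theory.

- **Saturation.** Countably many internal conditions can be satisfied simultaneously if every finite subfamily can.
- **Loeb measure.** The function $\mu(X)=\lim|X|/n$ on internal sets extends to a probability measure on $Q$. Each measurable set agrees almost everywhere (a.e.) with an internal set, and has internal subsets of measure arbitrarily close to its own.
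- **Fubini's theorem** holds for the corresponding measure on $Q\times Q$.

For $\tau>0$, define
$$a(\tau)=\lim\frac{\alpha(\tau n^2)}n,\qquad b=\sup_{\tau>0}a(\tau).$$
The function $a$ is nonincreasing. By (3) and monotone Riemann sums, the limit of the shortest reset length divided by $n^3$ is at most
$$\int_0^{1/2}a(\tau)\,d\tau. \tag{4}$$

## 3. Stable images

Call a word $w$ *stable* if $|w|=o(n^2)$ and its image $R=Qw$ satisfies $\mu(Ruw)=\mu(R)$ whenever $|u|<n$. We construct stable words in Section 7. Letting the words $uw$ act on $R$ is an idea of Berlinkov and Szykuła [BS].

Fix a stable word $w$ and put $\nu=\mu(R)$. A *move* is a word $z$ such that
$$|z|=o(n^2),\qquad Rz\subseteq R,\qquad \mu(Rz)=\nu.$$
We regard moves as maps $R\to R$. Every $uw$ with $|u|<n$ is a move. By strong connectivity, moves are *transitive*: for all $x,y\in R$, some move sends $x$ to $y$.

For internal $B\subseteq R$ we have $|B|-|Bz|\le|R|-|Rz|=o(n)$. It follows that
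$$\mu(Bz)=\mu(B)=\mu(z^{-1}B).$$
Thus moves preserve the measure on $R$.

For $x\in R$, put
$$N_\tau(x)=\{y\in R:D(x,y)\le\tau n^2\},\qquad \delta(\tau)=\max_{x\in R}\mu(N_\tau(x)).$$
The maximum is attained by choosing $x$ coordinatewise. The function $\delta$ is nondecreasing, so it has only countably many discontinuities.

**Lemma 3.** Let $\tau>0$ be a continuity point of $\delta$.

1. For every $x\in R$, we have $\mu(N_\tau(x))=\delta(\tau)$.
2. For every $x\in R$ and every move $z$, the sets $N_\tau(x)$ and $z^{-1}N_\tau(xz)$ agree a.e.
3. If $a(\tau)>0$, then $2\tau\le1-\nu+\delta(\tau)$.

*Proof.* For $\tau'<\tau''$, inequality (1) gives $z^{-1}N_{\tau'}(xz)\subseteq N_{\tau''}(x)$. Choosing $z$ so that $xz$ attains $\delta(\tau')$ yields
$$\delta(\tau')\le\mu(N_{\tau''}(x))\le\delta(\tau'').$$
This proves part 1.

For $\tau'<\tau''<\tau$, both sets in part 2 contain $z^{-1}N_{\tau''}(xz)$, which has measure at least $\delta(\tau')$. Both have measure $\delta(\tau)$. Letting $\tau'\uparrow\tau$ proves part 2.

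Part 3 is a pair count like the one in [BJ]. Let $q\in Q$ have maximum degree in $G_{\tau n^2}$. Choose $x\in R$ and $|u|<n$ with $xu=q$. For $\tau'>\tau$, the set $(R\setminus N_{\tau'}(x))u$ contains no neighbour of $q$, by (1). Its measure is at least $\nu-\delta(\tau')$, because $uw$ is a move. Letting $\tau'\downarrow\tau$, we see that the maximum degree is at most $(1-\nu+\delta(\tau))n+o(n)$. Now apply (2). ∎

In Sections 4 and 5, fix a continuity point $\tau$ and write $\delta=\delta(\tau)$. For bounded measurable functions on $R$, define
$$Ah(x)=\int_{N_\tau(x)}h\,d\mu,\qquad \langle g,h\rangle=\int_R gh\,d\mu.$$
By Fubini's theorem, $A$ is self-adjoint. Write $(h\circ z)(x)=h(xz)$. Lemma 3 gives
$$A1=\delta,\qquad A(h\circ z)=(Ah)\circ z. \tag{5}$$
These identities hold at **every** point of $R$, not only almost everywhere. This will let us use transitivity.

## 4. The dense case: uncrossing nonadjacent sets

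**Proposition 4.** If $\delta>0$ and an internal set $S\subseteq R$ spans $o(n^2)$ edges of $G_{\tau n^2}$, then $2\mu(S)\le\nu-\delta$.

*Proof.* Call a pair $(X,Y)$ of internal subsets of $R$ a *gap* if both have positive measure and $\langle A1_X,1_Y\rangle=0$. The two sets may overlap. The *size* of a pair is $\mu(X)+\mu(Y)$. If $\mu(S)>0$, then $(S,S)$ is a gap. So it suffices to show that every gap has size at most $\nu-\delta$.

Suppose the supremum $m$ of the sizes of gaps exceeds $\nu-\delta$. By Lemma 3(1), each side of a gap has measure at most $\nu-\delta$. So for gaps of size close to $m$, both measures are bounded away from zero. By saturation, some gap has size $m$. Again by saturation, the infimum of $\mu(X)$ over gaps of size $m$ is attained. Call the gaps attaining it *atoms*. By symmetry, atoms satisfy $0<\mu(X)\le m/2$.

Let $(X,Y)$ and $(X',Y')$ be atoms with $\mu(X\cap X')>0$. Consider
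$$(X\cap X',\,Y\cup Y')\qquad\text{and}\qquad(X\cup X',\,Y\cap Y').$$
Their sizes sum to $2m$. The first is a gap, so the second has size at least $m$. Since $\mu(X\cup X')<2\mu(X)\le m$, we get $\mu(Y\cap Y')>0$. Hence both are gaps of size $m$. Minimality gives $X=X'$ a.e., and then $Y=Y'$ a.e.

Up to null sets, distinct atoms therefore have disjoint first sides. So there are only finitely many atoms $(X_1,Y_1),\dots,(X_r,Y_r)$. By (5) and measure preservation, taking preimages under a move permutes them. Define
$$\Phi(x)=\bigl(A1_{X_1}(x),\dots,A1_{X_r}(x)\bigr).$$
By (5), $\Phi(xz)$ is obtained from $\Phi(x)$ by a permutation of coordinates that depends only on $z$. By transitivity, $\Phi$ takes finitely many values, and every move permutes these values.

The fibres of $\Phi$ are internal, since they can be told apart by comparing the numbers $|N_\tau(x)\cap X_j|/n$ with finitely many constants. There are at least two fibres, because $A1_{X_1}$ vanishes a.e. on $Y_1$ but has integral $\delta\mu(X_1)>0$.

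Choose a set $S_0$ with one point in each fibre, and fix a fibre $B$. For every $|u|<n$, the move $uw$ sends exactly one point of $S_0$ into $B$. This contradicts Lemma 1, applied to $S_0$ and $\{q:qw\in B\}$. ∎

## 5. The dense case: separated sets halve

Call $w$ *minimal* if it minimizes $\mu(Qw)$ among all words of length $o(n^2)$. Then $w$ is stable, and $uw$ is a move for every $u$ of length $o(n^2)$.

**Proposition 5.** If $w$ is minimal and $\delta>0$, then $a(\tau')\le b/2$ for every $\tau'>\tau$.

*Proof.* We may assume $b>0$. By saturation there is $\ell=o(n^2)$ with $\lim\alpha(\ell)/n\le b$. On the other hand, $\lim\alpha(\ell')/n\ge b$ for every $\ell'=o(n^2)$. Apply $w$ to a largest $(\ell+n+2|w|)$-separated set. This gives an $(\ell+n+|w|)$-separated set $S^*\subseteq R$ of measure $b$.

*Step 1: an exchange inequality.* Suppose $x,y\in R$ are merged by a word $u$ with $|u|\le\ell$. Lemma 3(2), applied to the move $uw$, shows that $N_\tau(x)=N_\tau(y)$ a.e. Hence $Ah(x)=Ah(y)$ for every $h$.

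Let $S\subseteq R$ be internal and $\ell$-separated. Let $C=\{x:Ah(x)\in J\}$ for some $h$ and some interval $J$. We have just seen that no edge of $G_\ell$ joins $C$ to $R\setminus C$. So
$$(S\cap C)\cup(S^*\setminus C)$$
is $\ell$-separated. Its internal subsets have measure at most $b$, and hence so does the set itself. Therefore
$$\mu(S\cap C)\le\mu(S^*\cap C). \tag{6}$$
For $h\ge0$, integrate (6) over the sets $C=\{Ah>c\}$ with $c\ge0$. This gives $\langle1_S,Ah\rangle\le\langle1_{S^*},Ah\rangle$. Since $A$ is self-adjoint and $h\ge0$ is arbitrary,
$$A1_S\le g\quad\text{a.e.},\qquad\text{where }g=A1_{S^*}. \tag{7}$$

*Step 2: $g$ is constant a.e.* Let $z=uw$ with $|u|<n$. The set $S^*z$ is $\ell$-separated, and $1_{S^*}\le1_{S^*z}\circ z$. By (5) and (7),
$$g\le(A1_{S^*z})\circ z\le g\circ z\quad\text{a.e.}$$
Applying $A$ gives $Ag(x)\le Ag(xz)$ for every $x$. These moves are transitive, so $Ag$ is constant.

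The function $h=1_{S^*}-b/\nu$ has integral zero, and $A^2h$ is constant. Hence $\langle Ah,Ah\rangle=\langle h,A^2h\rangle=0$. Thus $g=d$ a.e., where $d=b\delta/\nu>0$.

*Step 3: counting.* Apply $w$ to a largest $\tau'n^2$-separated set. The result is a $\tau n^2$-separated set $S\subseteq R$ of measure $a(\tau')$. The set $C=\{A1_S=0\}$ contains $S$, so (6) gives $\mu(S)\le\mu(S^*\cap C)$. By (7) and Step 2,
$$d\,\mu(S)=\langle1_S,g\rangle=\langle A1_S,1_{S^*}\rangle\le d\,\mu(S^*\setminus C).$$
Adding the two bounds on $\mu(S)$ gives $2\mu(S)\le b$. ∎

## 6. The sparse case: uncrossing weighted sets

**Proposition 6.** Suppose some stable word $w$ has $\delta(\tau)=0$ for some $\tau>0$. Let $v$ be any word of length $O(n)$.

1. If $|Qv|\ge2$, then each $x\in Qv$ has a partner $x'\in Qv\setminus\{x\}$ with $D(x,x')=o(n^2)$.
2. $2b\le\mu(Qv)$.

The idea is to replace separated sets by weight functions that lose almost no weight under words of linear length. Lemma 1 then gives nearly optimal functions avoiding any prescribed state, and we uncross those functions.

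*Proof.* If $D(p,q)=o(n^2)$ for all pairs, both claims are trivial. Otherwise, take any sufficiently small $\varepsilon\in(0,\tau/2)$, so that $T=\lceil\varepsilon n^2\rceil$ satisfies $\alpha(2T)\ge2$. Fix $\gamma\in(0,1)$ and a constant integer $K$ with $|v|\le(K-1)n$. Put
$$\eta=\frac{\gamma\varepsilon}{5K}.$$

*Step 1: admissible weights.* Apply Lemma 2 to $G_T$ and $\eta$, obtaining $E_0$. Call an integer $j\in(Kn,T]$ *good* if no edge $pq\in E_0$ has $D(p,q)=j$. There are at least $T-Kn-\eta n^2\ge T/2$ good integers. Define
$$f(j)=\min\Bigl\{1,\ \frac2T\,\bigl|\{i\le j:i\text{ is good}\}\bigr|\Bigr\}.$$
Then $f(j)=0$ for $j\le Kn$, and $f(j)=1$ for $j\ge T$. The increment $f(j)-f(j-1)$ lies in $[0,2/T]$ and vanishes unless $j$ is good.

An internal function $y$ on $Q$ with values between $0$ and $1$ is *admissible* if
$$y(p)+y(q)\le2f(D(p,q))\quad\text{for all distinct }p,q\in\operatorname{supp}y. \tag{8}$$
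Its support is then $Kn$-separated. The indicator of any internal $T$-separated set is admissible. The condition for a pair is preserved when either of its two weights is lowered.

Write $\|y\|=\sum_q y(q)$, and define
$$\psi(j)=\max\{0,\min\{1,2-j/T\}\},\qquad E(X)=\sum_{\{p,q\}\subseteq X,\ p\ne q}\psi(D(p,q)).$$
The value $E(X)$ lies between the numbers of edges that $X$ spans in $G_T$ and in $G_{2T}$. In particular, $E(Qw)=o(n^2)$. Since $\psi$ is nonincreasing and $1/T$-Lipschitz, (1) gives
$$E(Xu)\le E(X)+n^2|u|/T\le E(X)+|u|/\varepsilon. \tag{9}$$

Let $y^*$ maximize
$$F(y)=\|y\|-\frac\eta nE(\operatorname{supp}y)$$
over admissible functions. In each finite automaton, $F$ is upper semicontinuous on a compact set, so a maximizer exists. Put $M=F(y^*)$ and $X^*=\operatorname{supp}y^*$. Since $\alpha(2T)\ge2$, we have $M\ge2$, and hence $|X^*|\ge2$.

*Step 2: transporting weights.* Let $y$ be admissible and let $\sigma$ be a letter. Suppose $Z$ meets every edge of $G_T\setminus E_0$ inside $\operatorname{supp}y$. Lower the weights on $Z$ by $4/T$, stopping at zero, and move each remaining weight from $p$ to $p\sigma$. The letter is injective on the support, so no weights collide. At most $4|Z|/T$ weight is lost.

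The resulting function is admissible. Indeed, take two surviving states $p,q$ and put $j=D(p,q)$, so that $D(p\sigma,q\sigma)\ge j-1$. If $j>T$ or $pq\in E_0$, then $f(j-1)=f(j)$. Otherwise one of $p,q$ lies in $Z$, and their total weight fell by at least $4/T\ge2(f(j)-f(j-1))$.

Transport any admissible $y$ along $w$, using $Z=Q$ at each letter. The loss is at most $4n|w|/T=o(n)$, and the final support lies in $Qw$. Hence $M\ge\|y\|-o(n)$. Applying this to the indicator of a largest $T$-separated set, and to $y^*$, gives
$$M\ge\alpha(T)-o(n),\qquad E(X^*)=o(n^2). \tag{10}$$

*Step 3: avoiding a state.* We claim that for every $q\in Qv$ there is an admissible $y_q$ with
$$\operatorname{supp}y_q\subseteq Qv\setminus\{q\},\qquad F(y_q)\ge M-\gamma. \tag{11}$$

By Lemma 1, there is $u$ with $|u|<n$ such that the number of states of $X^*$ sent to $q$ by $uv$ is not one. Since $|uv|\le Kn$, this word is injective on $X^*$. So that number is zero.

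Transport $y^*$ along $uv$. By (9) and (10), all intermediate supports span $o(n^2)$ edges of $G_T$. Lemma 2 therefore lets us take $|Z|\le\eta n$ at every letter. The total weight lost is at most
$$Kn\cdot4\eta n/T\le4\eta K/\varepsilon.$$
By (9), the penalty term in $F$ rises by at most $\eta K/\varepsilon$. These two bounds sum to $\gamma$, which proves (11).

*Step 4: proof of part 1.* Suppose $x\in Qv$ has no $G_{2T}$-neighbour in $Qv$. Add weight $1$ at $x$ to $y_x$. This preserves admissibility and does not change the penalty. The new function has $F\ge M-\gamma+1>M$, a contradiction. So $x$ has a partner in $Qv$ with $D\le2T$. Since $\varepsilon$ can be arbitrarily small, part 1 follows.

*Step 5: proof of part 2.* This step is a weighted, approximate form of Hajnal's argument, carried out in each finite automaton. List the functions in (11) as $y_1,\dots,y_m$, where $m=|Qv|$. Define, pointwise,
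$$I_i=\min_{j\le i}y_j,\qquad U_i=\max_{j\le i}y_j,\qquad c_i=\max\{I_{i-1},\min\{y_i,U_{i-1}\}\}\quad(i\ge2).$$
The functions $I_i,c_i,U_i$ are the minimum, median and maximum of $I_{i-1},y_i,U_{i-1}$. Thus
$$I_i+c_i+U_i=I_{i-1}+y_i+U_{i-1}. \tag{12}$$

Each $c_i$ is admissible, because on any pair $p,q$ it is dominated by a single $y_j$. If $c_i\le y_i$ at both states, take $j=i$. Otherwise we may assume $c_i(p)=I_{i-1}(p)$, and we take $j<i$ with $y_j(q)=U_{i-1}(q)$.

Let $r_i=|\operatorname{supp}c_i\setminus\operatorname{supp}y_i|$. Every state counted by $r_i$ lies in $\operatorname{supp}I_{i-1}\setminus\operatorname{supp}I_i$, so $\sum_i r_i\le n$. Also,
$$E(\operatorname{supp}c_i)\le E(\operatorname{supp}y_i)+nr_i.$$
Since $F(c_i)\le M\le F(y_i)+\gamma$, it follows that
$$\|c_i\|-\|y_i\|\le\gamma+\eta r_i.$$

By (11), $I_m=0$ and $\|U_m\|\le|Qv|$. Summing (12) gives
$$|Qv|\ge2\|y_1\|-(\gamma+\eta)n\ge2(M-\gamma)-2\gamma n.$$
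By (10), $\mu(Qv)\ge2a(2\varepsilon)-2\gamma$. Let $\gamma$ and $\varepsilon$ tend to zero. ∎

## 7. Proofs of the theorems

### Two stable words

Let $\rho(t)=\min_{|u|\le t}|Qu|$, and put
$$\nu_0=\inf_{K\in\mathbb N}\ \lim\rho(Kn)/n.$$
Consider the following conditions on a length $L$, for $j=1,2,\dots$:
$$jn\le L\le n^2/j,\qquad \rho(2L+n)\ge(\nu_0-1/j)n.$$
Any finitely many of them hold for $L=Kn$ with $K$ a large constant. By saturation, some $L$ satisfies them all. A word $w_0$ attaining $\rho(L)$ is then stable, and its image $R_0$ has measure $\nu_0$.

Saturation also shows that the infimum of $\mu(Qw)$ over words of length $o(n^2)$ is attained. So there is a minimal word $w_1$. Appending $w_0$ keeps it minimal, so we may assume that $R_1=Qw_1\subseteq R_0$. For each $\tau>0$, the word $w_1$ is injective on $\tau n^2$-separated sets. Hence
$$\mu(R_1)\ge b. \tag{13}$$

Write $\delta_0,\delta_1$ for the functions $\delta$ belonging to $w_0,w_1$.

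**Proposition 7.** We have $b<1/2$. For every $\tau>1/2-b$,
$$a(\tau)\le\max\bigl\{0,\min\{b/2,\ 1/2-\tau\}\bigr\}. \tag{14}$$

*Proof.* Let $\tau>\max\{0,1/2-b\}$ be a continuity point of $a$, $\delta_0$ and $\delta_1$, with $a(\tau)>0$.

Suppose $\delta_0(\tau)=0$. Proposition 6(2), applied to words attaining $\rho(Kn)$ for every constant $K$, gives $\nu_0\ge2b$. Then Lemma 3(3) gives $2\tau\le1-2b$, a contradiction. Thus $\delta_0(\tau)>0$.

By Proposition 4 and Lemma 3(3), every internal $S\subseteq R_0$ spanning $o(n^2)$ edges of $G_{\tau n^2}$ satisfies
$$\mu(S)\le\frac{\nu_0-\delta_0(\tau)}2\le\frac12-\tau. \tag{15}$$
Apply this to the $w_0$-image of a largest $\tau'n^2$-separated set, and let $\tau'\downarrow\tau$. We obtain $a(\tau)\le1/2-\tau$.

By (13), $\mu(R_1)>1/2-\tau$. So (15) shows that $R_1$ does not span $o(n^2)$ edges, and hence $\delta_1(\tau)>0$. Proposition 5 and continuity give $a(\tau)\le b/2$.

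The common continuity points are dense and $a$ is nonincreasing. Approaching from the left therefore proves (14) for all $\tau>\max\{0,1/2-b\}$. If $b\ge1/2$, this covers every $\tau>0$ and gives $b\le b/2$, which is impossible. ∎

### Proof of Theorem A

Use $a\le b$ on $(0,1/2-b]$, and (14) beyond that point. Then
$$\int_0^{1/2}a(\tau)\,d\tau\le b\Bigl(\frac12-b\Bigr)+\frac{b^2}4+\frac{b^2}8
=\frac1{10}-\frac58\Bigl(b-\frac25\Bigr)^2\le\frac1{10}.$$
By (4), this proves the theorem for strongly connected automata.

An arbitrary synchronizing automaton has a unique strongly connected component closed under all letters. This *sink component* is synchronizing, and every state can be sent into it in fewer than $n$ letters. So a word of length at most $n^2$ sends all states into it. Follow this word by a reset word for the component. ∎

### Proof of Theorem B

Proposition 7 gives $a(\tau)\le\max\{0,1/2-\tau\}$ for all $\tau>0$.

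A sequence of counterexamples would give a $\tau n^2$-separated set with at least two states and measure $\kappa$, where $\tau>\max\{0,1/2-\kappa\}$. By (2), $\tau\le1/2$. Hence $\kappa\le a(\tau)\le1/2-\tau$, a contradiction. ∎

### Proof of Theorem C

First suppose the automata are strongly connected. Let $|v|=O(n)$, $|Qv|\ge2$ and $x\in Qv$. We claim that $D(x,x')=o(n^2)$ for some $x'\in Qv\setminus\{x\}$.

Otherwise there is $\tau>0$ with $D(x,x')>2\tau n^2$ for all such $x'$. By (1), the state $xw_1$ has no $G_{\tau n^2}$-neighbour in $Qvw_1$. This set has full measure in $R_1$, because $w_1$ is minimal. By Lemma 3(1), $\delta_1$ vanishes at its continuity points below $\tau$. Proposition 6(1) now gives a contradiction, proving the claim.

Taking $v$ empty proves the compress-with-another bound.

For triples, let $v$ be a non-injective letter and let $x$ have at least two preimages under it. If $|Qv|=1$, we are done. Otherwise, follow $v$ by a word of length $o(n^2)$ merging $x$ with another state of $Qv$. The resulting word merges three states.

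For an arbitrary synchronizing automaton, apply this to the sink component if it has at least three states. If it has at most two, send any three states into it in at most $3n$ letters. At most one further letter merges them. ∎

## References

- **[BJ]** N. Behague, J. R. Johnson, Synchronizing times for $k$-sets in automata, *Electron. J. Combin.* 29 (2022), P3.41.
- **[BS]** M. Berlinkov, M. Szykuła, Algebraic synchronization criterion and computing reset words, *Inform. Sci.* 369 (2016).
- **[ES]** G. Elek, B. Szegedy, A measure-theoretic approach to the theory of dense hypergraphs, *Adv. Math.* 231 (2012); arXiv:0810.4062.
- **[F]** P. Frankl, An extremal problem for two families of sets, *European J. Combin.* 3 (1982).
- **[FS]** R. Ferens, M. Szykuła, Completely reachable automata: a quadratic decision algorithm and a quadratic upper bound on the reaching threshold, arXiv, 2022.
- **[GJ]** F. Gonze, R. Jungers, On the synchronizing probability function and the triple rendezvous time for synchronizing automata, *SIAM J. Discrete Math.* 30 (2016).
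- **[GJT]** F. Gonze, R. Jungers, A. Trahtman, A note on a recent attempt to improve the Pin–Frankl bound, arXiv:1412.0975.
- **[Hj]** A. Hajnal, A theorem on $k$-saturated graphs, *Canad. J. Math.* 17 (1965).
- **[Hm]** Y. O. Hamidoune, On the connectivity of Cayley digraphs, *European J. Combin.* 5 (1984).
- **[L]** P. Loeb, Conversion from nonstandard to standard measure spaces and applications in probability theory, *Trans. Amer. Math. Soc.* 211 (1975).
- **[P]** J.-E. Pin, On two combinatorial problems arising from automata theory, *Ann. Discrete Math.* 17 (1983).
- **[RS]** I. Ruzsa, E. Szemerédi, Triple systems with no six points carrying three triangles, *Colloq. Math. Soc. János Bolyai* 18 (1978).
- **[RV]** E. Rodaro, R. Venturi, On the structure of possible minimal counterexamples to the Černý conjecture, arXiv:2612.02285.
- **[S1]** M. Szykuła, Improving the upper bound on the length of the shortest reset words, STACS 2018; extended version arXiv:1702.05455.
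- **[S2]** M. Szykuła, Synchronizing automata: open problems, *EPTCS* 451 (2026); arXiv:2608.24245.
- **[Sh]** Y. Shitov, An improvement to a recent upper bound for synchronizing words of finite automata, *J. Autom. Lang. Comb.* 24 (2019).
- **[Sz]** E. Szemerédi, Regular partitions of graphs, *Colloq. Internat. CNRS* 260 (1978).
- **[T]** A. Trahtman, Modifying the upper bound on the length of minimal synchronizing word, arXiv:1104.2409.
- **[Z]** E. Zhang, The triple rendezvous time of a synchronizing automaton can be $\lfloor4n/3\rfloor$, arXiv:2609.19173.
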